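\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsfonts}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\SOS}{\mathrm{SOS}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}

\title[Paley Graphs and Sums of Squares]{Paley Graphs and their Sum-of-Squares Relaxations of Every Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $q \equiv 1 \pmod 4$ be a prime power and let $G(q)$ be the Paley graph of order $q$. For each $d \geq 1$, the sum-of-squares relaxation of degree $2d$ gives an upper bound, $\SOS_{2d}(G(q))$, for the clique number of $G(q)$. We prove that $\SOS_{2d}(G(q)) \geq c_d \, q^{1/4}$, where $c_d>0$ depends only on $d$. Thus the polynomial lower bound of Kunisky and Yu in degree four persists in every degree, with an exponent that does not decay. In particular, no fixed level of the hierarchy can prove the conjectured bound $p^{o(1)}$ for the clique number at prime orders $p$. The proof rests on new estimates for character sums attached to graphs, which we obtain from Deligne's theorem and the Orlik--Solomon algebra modulo two.
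\end{abstract}

\maketitle

\section{Introduction}\label{sec_Intro}
Let $q \equiv 1 \pmod 4$ be a prime power. The Paley graph $G(q)$ has the finite field $\F_q$ as its vertex set, two vertices being adjacent when their difference is a non-zero square. It is classical that its clique number $\omega(G(q))$ is at most $\sqrt{q}$. For prime order $p$ this was improved to $(1+o(1))\sqrt{p/2}$ by Hanson and Petridis \cite{HP}, and very recently to $O(p^{2/5})$ by Cochrane \cite{C}. It is conjectured that $\omega(G(p))$ is bounded by a power of $\log p$, but even the bound $p^{o(1)}$ is open.

The sum-of-squares, or Lasserre, hierarchy is a general source of upper bounds for clique numbers. For a graph $G$ and an integer $d \geq 1$, consider the real functions $y$, defined on sets of at most $2d$ vertices, which satisfy
\begin{equation}\label{for_SOS}
y(\emptyset)=1, \quad y(\alpha)=0 \textup{ unless $\alpha$ is a clique}, \quad \bigl( y(\alpha \cup \beta) \bigr)_{|\alpha|,|\beta| \leq d} \succeq 0.
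\end{equation}
Then $\SOS_{2d}(G)$ is the maximum of $\sum_v y(\{v\})$ over all such $y$. These numbers decrease to $\omega(G)$ as $d$ grows. The first is the theta number of the complement of $G$, and Lov\'asz \cite{L2} showed that $\SOS_2(G(q))=\sqrt{q}$. For the random graph on $n$ vertices, Barak, Hopkins, Kelner, Kothari, Moitra and Potechin \cite{BHK} proved that every fixed level has value $n^{1/2-o(1)}$.

Bandeira \cite[Open Problem 8.4]{Ba}, following a suggestion of Mixon, asked whether the hierarchy does better on Paley graphs; see also \cite[Entry 12]{BDL}. In 2023, Kunisky and Yu \cite{KY} proved that
\begin{equation}\label{for_KY}
\SOS_4(G(p)) \gg p^{1/3}.
\end{equation}
They also showed that some of the matrix norm bounds on which \cite{BHK} relies are false for $G(p)$, so that the proof for random graphs does not carry over. Lower bounds for weaker, block-diagonal, relaxations are given in \cite{WSK}. These results leave open the possibility that the exponent of $\SOS_{2d}(G(p))$ tends to zero with growing $d$, which would prove $\omega(G(p))=p^{o(1)}$.

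Our aim here is to rule this out. We show that the exponent is at least $1/4$ in every degree.

\section{Statement of Results}\label{sec_Results}
We state the lower bound first, and then two estimates for character sums which are used to prove it.

\subsection{The Sum-of-Squares Relaxations}
\begin{theorem}\label{thm_Main}
Let $d \geq 1$ be an integer. There is a constant $c_d>0$ such that, for every prime power $q \equiv 1 \pmod 4$,
\begin{equation*}
\SOS_{2d}(G(q)) \geq c_d \, q^{1/4}.
\end{equation*}
\end{theorem}

\begin{cor}\label{cor_Degree}
If $\SOS_{2d(p)}(G(p)) = o(p^{1/4})$ as $p \to \infty$ along a sequence of primes, then $d(p) \to \infty$ along that sequence.
\end{cor}
\noindent
If $n_p$ is the least quadratic non-residue modulo $p$, then $\{0,1,\dots,n_p-1\}$ is a clique. So every upper bound for $\omega(G(p))$ is one for $n_p$. By Theorem \ref{thm_Main}, no fixed level of the hierarchy recovers in this way the bound $n_p \ll_\epsilon p^{1/(4\sqrt{e})+\epsilon}$ of Burgess \cite{Bu}.

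We do not determine the order of $\SOS_{2d}(G(p))$, and we do not decide whether some fixed level saves a power of $p$ over $\sqrt{p}$. For $d=2$ and prime order, (\ref{for_KY}) is stronger than Theorem \ref{thm_Main}.

\subsection{Character Sums Attached to Graphs}
Let $\chi$ be the quadratic character of $\F_q$, with $\chi(0)=0$. For a finite simple graph $\Gamma$ with vertex set $V$, and $x \in \F_q^V$, define
\begin{equation*}
\chi_\Gamma(x) := \prod_{uv \in E(\Gamma)} \chi(x_u-x_v).
\end{equation*}
This is well defined as $\chi(-1)=1$. Let $\chi^*_\Gamma(x)$ equal $\chi_\Gamma(x)$ if $x$ is injective, and zero otherwise. We write $x_A$ for the restriction of $x$ to $A \subseteq V$, $\E$ for the uniform average, and $\|f\|=(\E f^2)^{1/2}$ for a real function $f$. Until Section \ref{sec_ProofMain}, constants implied by $\ll$ depend only on $|V|$.

\begin{theorem}\label{thm_Weil}
Let $V=I \sqcup P \sqcup Q$, where $I$ is an independent set containing no isolated vertex of $\Gamma$. Suppose that there are $\nu$ disjoint edges between $P$ and $Q$. Then, for every injective $x_Q$,
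\begin{equation*}
\sum_{x_I, \, x_P} \chi_\Gamma(x) \ll q^{|P|+|I|/2-\nu/4},
\end{equation*}
where the sum is subject to $x_u \neq x_v$ for all distinct $u,v \in V$ not both in $I$.
\end{theorem}
\noindent
When $\nu=0$ this follows from Weil's bound in each variable $x_i$, $i \in I$. The theorem says that the edges between $P$ and $Q$ still produce cancellation after those variables have been summed. It leads to the following bilinear estimate.

\begin{theorem}\label{thm_Bilinear}
Let $A,B \subseteq V$ and put $L=A \setminus B$, $R=B \setminus A$ and $W=V \setminus (A \cup B)$. Let $E_0$ be a set of edges of $\Gamma$, each joining $L$ to $W \cup R$ or joining $W$ to $R$. Suppose that each vertex of $L$ lies on at most one edge of $E_0$, that each vertex of $W \cup R$ lies on at most two, and that the edges of $E_0$ between $W$ and $R$ are disjoint. Then, for all real functions $f$ and $g$,
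\begin{equation*}
\E_x \, f(x_A) \, g(x_B) \, \chi^*_\Gamma(x) \ll q^{-|E_0|/4} \, \|f\| \, \|g\|.
\end{equation*}
\end{theorem}
\noindent
These two theorems are proved in Section \ref{sec_ProofSums}. In Section \ref{sec_Diagrams} we use them to factor an arbitrary graph into two outer parts of a special kind and a middle part of small norm. Theorem \ref{thm_Main} is deduced in Section \ref{sec_ProofMain}.

\section{Preliminaries}\label{sec_Prelim}
Cohomology in this section is \'etale cohomology over $\overline{\F}_q$.

\subsection{Hyperplane Arrangements}
Let $U$ be the complement in $\mathbb{A}^n$ of finitely many distinct affine hyperplanes $H=\{\ell_H=0\}$ defined over $\F_q$. Let $\cA$ be the Orlik--Solomon algebra of this arrangement over $\F_2$, with generators $e_H$. We recall some standard facts from \cite{OT}. There is a decomposition $\cA=\bigoplus_F \cA_F$ over the non-empty intersections $F$ of hyperplanes. Here $\cA_F$ is spanned by the monomials whose hyperplanes intersect in $F$, lies in degree $\operatorname{codim} F$, and depends only on the hyperplanes containing $F$. The algebra of a product of arrangements is the tensor product of their algebras. Finally, $H^*(U,\mathbb{Z}_2)$ is torsion-free, and sending $e_H$ to the Kummer class of $\ell_H$ gives an isomorphism $\cA \cong H^*(U,\F_2)$. (The proof of this by deletion and restriction applies in odd characteristic, using the Gysin sequence; see also \cite{Ch}.)

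The following lemma is the \'etale form of a bound of Cohen and Orlik \cite{CO}. The proof uses the transfer sequence, as in \cite{Y}.

\begin{lemma}\label{lem_Aomoto}
Let $\ell$ be the product of some of the $\ell_H$, let $\theta$ be the sum of the corresponding $e_H$, and let $\cL$ be the rank one $2$-adic sheaf on $U$ with trace function $\chi(\ell)$. Regard $\cA$ as a complex under multiplication by $\theta$. Then $\dim H^i(U,\cL) \leq \dim H^i(\cA,\theta)$. If $H^i(\cA,\theta)=0$ for all $i<r$, then
\begin{equation*}
\Bigl| \sum_{x \in U(\F_q)} \chi(\ell(x)) \Bigr| \leq (\dim \cA) \, q^{n-r/2}.
\end{equation*}
\end{lemma}

\begin{proof}
Let $\pi: \widetilde{U} \to U$ be the double cover $z^2=\ell$. The connecting maps of $0 \to \F_2 \to \pi_*\F_2 \to \F_2 \to 0$ are multiplication by $\theta$. Hence
\begin{align*}
\dim \cA^i + \dim H^i(U,\cL) &= \dim H^i(\widetilde{U},\mathbb{Q}_2)\\
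&\leq \dim H^i(\widetilde{U},\F_2) = \dim \cA^i + \dim H^i(\cA,\theta).
\end{align*}
This proves the first statement. In the second, Poincar\'e duality gives $H^j_c(U,\cL)=0$ for $j>2n-r$. We conclude by the trace formula and Deligne's theorem \cite[Thm 3.3.1]{D} that $H^j_c(U,\cL)$ has weights at most $j$.
\end{proof}

\subsection{Families of Character Sums}
For a set $\Delta$ of pairs of vertices, let $1_\Delta(x)$ be $1$ if $x_u \neq x_v$ for all $uv \in \Delta$, and $0$ otherwise. The next lemma turns a bound in mean square into a bound at every injective point. This use of moments is taken from Xu \cite{X}.

\begin{lemma}\label{lem_Pointwise}
Let $V=X \sqcup T$ with $|X| \geq 2$, and let $F_n(x_X)=\sum_{x_T} \chi_\Gamma(x) 1_\Delta(x)$, formed over the field $\F_{q^n}$. If $\|F_n\|^2=O(q^{n|T|})$ as $n \to \infty$, then $F_1(x_X) \ll q^{|T|/2}$ for every injective $x_X$.
\end{lemma}

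\begin{proof}
Let $m=|X|$ and let $Z_m$ be the scheme of $m$ distinct ordered points of $\mathbb{A}^1$ over $\mathbb{Z}[1/2]$. Split the sum according to which coordinates of $x$ coincide. On $Z_m$ this expresses $F_n$ as a sum of boundedly many trace functions of complexes $R\pi_!\cL$, where $\pi: Z_{m+r} \to Z_m$ is the projection, $0 \leq r \leq |T|$, and $\cL$ is a quadratic Kummer sheaf. The moduli space $\overline{M}_{0,m+r+1}$, pulled back along $Z_m \to M_{0,m+1}$, is a smooth proper compactification of $\pi$ whose boundary has relative normal crossings. For such a family, over a normal base of generic characteristic zero, the sheaves $R^i\pi_!\cL$ are lisse \cite[4.7.1]{K}. Their ranks are $\ll 1$ by Lemma \ref{lem_Aomoto}, and over $\F_q$ their irreducible constituents are pure of integer weight \cite[Thms 3.3.1 \& 3.4.1]{D}.

So on $Z_m$ we have $F_n=\sum_{\mathcal{G}} a_{\mathcal{G}} \, t_{\mathcal{G},n}$. Here the $\mathcal{G}$ are distinct irreducible pure lisse sheaves with trace functions $t_{\mathcal{G},n}$, the $a_{\mathcal{G}}$ are non-zero integers, and $\sum |a_{\mathcal{G}}| \operatorname{rank} \mathcal{G} \ll 1$. We may assume that the sum is not empty. It suffices to show that the largest weight $w$ in it is at most $|T|$.

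By the trace formula and Deligne's theorem,
\begin{equation*}
q^{-n(m+w)} \sum_{x \in Z_m(\F_{q^n})} |F_n(x)|^2 = \phi(n)+o(1),
\end{equation*}
where $\phi(n)$ comes from the groups $H^{2m}_c(Z_m, \mathcal{G} \otimes \mathcal{H}^\vee)$ with $\mathcal{G}$ and $\mathcal{H}$ of weight $w$. It is a linear combination of $n$-th powers of numbers of modulus one. The sheaves $\mathcal{G} \otimes \mathcal{H}^\vee$ are semisimple, so by Schur's lemma the number $1$ has coefficient $\sum a_{\mathcal{G}}^2>0$, summed over the $\mathcal{G}$ of weight $w$. Thus $\phi$ has positive mean value, and the hypothesis gives $w \leq |T|$.
\end{proof}

\section{Proofs of Theorems \ref{thm_Weil} and \ref{thm_Bilinear}}\label{sec_ProofSums}
We obtain Theorem \ref{thm_Weil} from the vanishing of cohomology in low degrees. See \cite{M} for recent uses of this principle on configuration spaces.

\begin{proof}[Proof of Theorem \ref{thm_Weil}]
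Let $N(i) \subseteq P \cup Q$ be the set of neighbors of $i \in I$. We first show that it is enough to prove the bound when $x_i$ is only required to differ from the $x_u$ with $u \in N(i)$. The remaining conditions on $x_i$ have indicator $1-\sum_u [x_i=x_u]$, where $u$ runs over $(P \cup Q) \setminus N(i)$. Expand the product of these indicators. Setting $x_i=x_u$ deletes $i$ and changes only edges at $u$. So it lowers $|I|$ by one and $\nu$ by at most one, and this lowers the exponent in the theorem.

Let $\cA$ be the algebra of the arrangement in $\mathbb{A}^{I \cup P}$ which consists of the hyperplanes $x_u=x_v$, for $u \in P$ and $v \in (P \cup Q) \setminus \{u\}$, and for $u \in I$ and $v \in N(u)$. Write $e_{uv}$ for its generators, and put $e_{uv}=0$ if $u,v \in Q$. Let $\theta=\sum_{uv \in E(\Gamma)} e_{uv}$. By Lemma \ref{lem_Aomoto} it suffices to prove
\begin{equation}\label{for_Vanish}
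H^r(\cA,\theta)=0 \quad \textup{for } r<|I|+\nu/2.
\end{equation}

Let $\cB$ be the algebra of the hyperplanes which do not involve $I$. The projection to the coordinates $x_P$ has products of punctured lines as fibers, and $\cA$ is a free $\cB$-module on the monomials $\prod_{i \in I'} e_{iu_i}$, where $I' \subseteq I$ and $u_i \in N(i)$. For distinct $u,v \in N(i)$ we have
\begin{equation}\label{for_Arnold}
e_{iu}^2=0 \qquad \textup{and} \qquad e_{iu}e_{iv}=e_{uv}(e_{iu}+e_{iv}).
\end{equation}
Filter $\cA$ by the degree in $\cB$. The associated graded complex is the tensor product of $\cB$ with the complexes $\F_2 \to \F_2^{N(i)}$, $1 \mapsto (1,\dots,1)$. These maps are injective as $N(i) \neq \emptyset$. So the first page of the spectral sequence has a single row, and
\begin{equation*}
H^{r+|I|}(\cA,\theta) \cong H^r(\cB \otimes \mathcal{V}, \partial), \qquad \textup{where } \mathcal{V}=\bigotimes_{i \in I} \F_2^{N(i)} / \langle (1,\dots,1) \rangle.
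\end{equation*}
By (\ref{for_Arnold}), $\partial=\sum e_{uv} \otimes t_{uv}$, summed over the pairs in $P \cup Q$, with
\begin{equation*}
t_{uv}=\varepsilon_{uv}+\sum_{i \, : \, u,v \in N(i)} (1+s_{i,uv}).
\end{equation*}
Here $\varepsilon_{uv}$ is $1$ if $uv$ is an edge and $0$ otherwise, and $s_{i,uv}$ interchanges the coordinates $u$ and $v$ in the $i$-th factor of $\mathcal{V}$. For fixed $u$ and $v$ the operators $1+s_{i,uv}$ commute, and they have square zero in characteristic two. Therefore $t_{uv}$ is invertible whenever $uv$ is an edge.

Now $\cB=\bigoplus_\pi \cB_\pi$, where $\pi$ runs over the partitions of $P \cup Q$ with at most one element of $Q$ in each block. The degree of $\cB_\pi$ is $\sum_{b \in \pi}(|b|-1)$. Multiplication by $e_{uv}$ is either zero on $\cB_\pi$ or merges the blocks of $u$ and $v$. Call one of the $\nu$ given edges \emph{free} in $\pi$ if its two ends form a union of blocks. Merging blocks creates no free edge. So we may filter $\cB \otimes \mathcal{V}$ by the number of free edges, and the associated graded complex is a direct sum of complexes $C_F$, indexed by the set $F$ of free edges.

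Suppose that $uv \in F$. Write $C_F=C' \oplus C''$, according to whether $u$ and $v$ are singleton blocks or form one block. Then $C''$ is a subcomplex. The component $C' \to C''$ of the differential is $e_{uv} \otimes t_{uv}$, which is bijective. Hence $C_F$ is exact. If $F=\emptyset$, then each of the $\nu$ edges has an end in a block of size at least two, so $C_F$ lies in degrees at least $\nu/2$. This proves (\ref{for_Vanish}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_Bilinear}]
Let $C=A \cap B$. By Cauchy--Schwarz it suffices to prove the bound for each fixed injective $x_C$. Absorb into $f$ the edges inside $A$ and the condition that $x_L$ is injective. What remains, averaged over $x_W$, is a kernel $K(x_L,x_R)$. By the Schur test, the square of its norm is at most
\begin{equation}\label{for_Schur}
\max_{x_R} \; \E_{x_{R'}} \bigl| \E_{x_L} K(x_L,x_R) K(x_L,x_{R'}) \bigr|.
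\end{equation}
The inner average is a character sum for the graph made of two copies of $\Gamma$ glued along $A$, with no edges inside $A$. We write $W'$ and $R'$ for the second copies of $W$ and $R$.

Split the sum according to which coordinates in $W \cup R$ equal which coordinates in $W' \cup R'$. Consider a pattern with $j$ equal pairs. Identify these pairs of vertices and delete double edges. In the resulting graph let $Q$ be the image of $C \cup R \cup R'$, let $P$ be the set of other vertices outside $L$, and let $I$ be the set of non-isolated vertices of $L$. Each isolated vertex of $L$ contributes a constant factor in $[0,1]$.

The two copies of $E_0$ contain $2|E_0|$ edges. At most $4j$ of them meet one of the $2j$ identified vertices, and the others survive. Suppose that $\nu$ of these others avoid $L$. They are disjoint edges between $P$ and $Q$. The rest meet $I$, at most two at each vertex. So $2|I|+\nu \geq 2|E_0|-4j$. The pattern removes $j$ free variables, so by Theorem \ref{thm_Weil} its contribution to (\ref{for_Schur}) is
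\begin{equation*}
\ll q^{-j-|I|/2-\nu/4} \leq q^{-|E_0|/2}. \qedhere
\end{equation*}
\end{proof}

\section{Diagrams and their Factorization}\label{sec_Diagrams}
A \emph{diagram} is a graph $\Gamma$ with two subsets $A,B$ of its vertex set $V$, called its left and right sides. Diagrams are the shapes which index the graph matrices of \cite{AMP, BHK}, and the idea of cutting a shape into left, middle and right parts comes from \cite{BHK}. We will need to cut in different places.

The vertices in $W=V \setminus (A \cup B)$ are \emph{hidden}, and the \emph{size} of $\Gamma$ is
\begin{equation*}
s(\Gamma):=|V|-\tfrac12(|A|+|B|).
\end{equation*}
The transpose $\Gamma^t$ is obtained by interchanging the sides. We write $\Gamma=\Gamma_1 \circ \Gamma_2$ if $V=V_1 \cup V_2$, $E(\Gamma)=E(\Gamma_1) \sqcup E(\Gamma_2)$, $A=A_1$, $B=B_2$ and $V_1 \cap V_2=B_1=A_2$. We call $V_1 \cap V_2$ the \emph{middle set}. Composition is associative, and sizes add under it.

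We say that $\Gamma$ \emph{has gain} $\mu$ if there is a set $\Delta$ of pairs of vertices such that, for all $q \equiv 1 \pmod 4$ and all $f$ and $g$,
\begin{equation}\label{for_Gain}
\E_x \, f(x_A) \, g(x_B) \, \chi_\Gamma(x) 1_\Delta(x) \ll q^{-\mu/4} \, \|f\| \, \|g\|.
\end{equation}
Every diagram has gain $0$, and the diagram in Theorem \ref{thm_Bilinear} has gain $|E_0|$. Gains are preserved by transposition. They add under composition, because the choice $\Delta=\Delta_1 \cup \Delta_2$ gives the product of the two operators.

We will produce factorizations as follows. For $N \subseteq A \setminus B$, let $D=D(N)$ be the set of vertices outside $A$ with a neighbor in $N$, and put $A'=(A \setminus N) \cup D$. Let $\Gamma_N$ be the diagram on $A \cup D$, with sides $A$ and $A'$, whose edges are those meeting $N$. Then $\Gamma=\Gamma_N \circ (\Gamma-N)$, where $\Gamma-N$ has sides $A'$ and $B$. We call this \emph{peeling $N$ from the left}. The factor $\Gamma_N$ has no hidden vertices and has size $\frac12(|N|+|D|)$. Peeling a set $N \subseteq B \setminus A$ from the right is defined symmetrically, and then $D(N)$ denotes its set of neighbors outside $B$.

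The next definition is a variant of zero forcing \cite{AIM}. A set $T \subseteq V$ is \emph{forced} if there is a height function $h: V \to \mathbb{Z}_{\geq 0}$, positive exactly on $T$, and a choice of two neighbors of each $v \in T$, called its \emph{children}, such that
\begin{itemize}
\item[(a)] the $2|T|$ children are distinct; and
\item[(b)] each child of $v$ has height less than $h(v)$, and has no neighbor of height greater than $h(v)$.
\end{itemize}
A subset of a forced set is forced, as we may lower the other heights to zero. If $T$ is forced then $2|T| \leq |V|$. If also $T \neq \emptyset$, then $|V \setminus T| \geq 2$, as we see from the children of a lowest vertex of $T$.

The \emph{defect} $\kappa(\Gamma)$ of a diagram is the least value of $|W \setminus T|$ over the forced sets $T \subseteq W$. If $T$ is forced in $\Gamma_1 \circ \Gamma_2$, then $T \cap W_i$ is forced in $\Gamma_i$, since every edge meeting $W_i$ belongs to $\Gamma_i$. Thus
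\begin{equation}\label{for_Defect}
\kappa(\Gamma_1)+\kappa(\Gamma_2) \leq \kappa(\Gamma_1 \circ \Gamma_2).
\end{equation}
Sums over forced sets exhibit square-root cancellation, which gives the following.

\begin{lemma}\label{lem_Forced}
Every diagram $\Gamma$ has gain $2(|W|-\kappa(\Gamma))$.
\end{lemma}

\begin{proof}
Let $T \subseteq W$ be a largest forced set, which we may assume is non-empty. Give the graph $\Gamma$ the new sides $X=V \setminus T$ and $\emptyset$. For $j=1,2,\dots$ in turn, peel from the left the set $N$ of children of the vertices of height $j$. Before this step the left side consists of the remaining vertices of height less than $j$. So, by (b), it contains $N$, and $D(N)$ is the set of vertices of height $j$. The edges from these vertices to their children give the factor gain $2|D(N)|$, by Theorem \ref{thm_Bilinear}. In total the new diagram has gain $2|T|$.

Therefore there is a set $\Delta$ such that $F(x_X)=\sum_{x_T} \chi_\Gamma(x)1_\Delta(x)$ satisfies $\|F\| \ll q^{|T|/2}$ for every $q \equiv 1 \pmod 4$. By Lemma \ref{lem_Pointwise}, $F(x_X) \ll q^{|T|/2}$ for every injective $x_X$. Add all pairs in $X$ to $\Delta$. As $A \cup B \subseteq X$, Cauchy--Schwarz now gives (\ref{for_Gain}) with $\mu=2|T|$.
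\end{proof}

Let $\sigma$ be a diagram with no edge inside its right side $S$. Gluing two copies of $\sigma$ along $S$ gives its \emph{double} $\widehat{\sigma}=\sigma \circ \sigma^t$. We call $\sigma$ a \emph{funnel} if $\kappa(\widehat{\sigma})=0$.

\begin{prop}\label{prop_Factor}
Every diagram $\Gamma$ can be written as $\sigma_1 \circ \tau \circ \sigma_2^t$, where $\sigma_1$ and $\sigma_2$ are funnels and $\tau$ has gain $s(\tau)-\kappa(\Gamma)$.
\end{prop}

\begin{proof}
Write $\Gamma=\Gamma_1 \circ \Gamma_2^t$ with a middle set $S_0$ of least possible cardinality. By (\ref{for_Defect}) it suffices to write $\Gamma_i=\sigma_i \circ \tau_i$, where $\sigma_i$ is a funnel and $\tau_i$ has gain $s(\tau_i)-\kappa(\Gamma_i)$. We treat $\Gamma_1$ in three steps. Throughout, $A$, $B$ and $W$ refer to the diagram which remains after the peeling done so far.

\medskip\noindent
\underline{Step 1 (peeling from the right):}
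As long as there is a non-empty $N \subseteq B \setminus A$ with $|D(N)| \leq 2|N|$, choose a minimal one and peel it from the right. Let $D=D(N)$. For non-empty $D' \subseteq D$, the vertices of $N$ with no neighbor in $D'$ form a proper subset $N'$ of $N$. By minimality, $2|N'| \leq |D(N')| \leq |D|-|D'|$. Hence $D'$ has $|N|-|N'| \geq |D'|/2$ neighbors in $N$. By Hall's theorem we can assign to each vertex of $D$ a neighbor in $N$, using each at most twice. So the factor has gain $|D|$, by Theorem \ref{thm_Bilinear}.

When the process stops, the total gain of these factors exceeds their total size by $\frac12\sum(|D|-|N|)=\frac12(|B|-|S_0|)$. This is non-negative, because $B$ is the middle set of a factorization of $\Gamma$. We also have
\begin{equation}\label{for_Right}
|D(N)| \geq 2|N| \quad \textup{for all } N \subseteq B \setminus A.
\end{equation}

\medskip\noindent
\underline{Step 2 (peeling from the left):}
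As long as there is a non-empty $N \subseteq A \setminus B$ with $|N| \geq 2|D(N)|$, choose a minimal one and peel it from the left. With $D$, $D'$ and $N'$ defined as before, minimality now gives $|N'| \leq 2(|D|-|D'|)$. Hence $D'$ has at least $2|D'|$ neighbors in $N$. By Hall's theorem we can choose two children in $N$ for each vertex of $D$, all distinct. If this is the $j$-th peeling of Step 2, give the vertices of $D$ height $j$.

Let $\sigma_1$ be the composition of these factors. If there are none, let it be the edgeless diagram on $A$ with both sides $A$. The vertices of its left side have height $0$. Every edge of $\sigma_1$ meets a peeled vertex, so none lies inside its right side. Our choices show that the complement of its left side is forced, with all children outside its right side. Copy the heights to the other half of $\widehat{\sigma}_1$, together with the children of those vertices which are duplicated. Doubling gives no child a new neighbor, so $\kappa(\widehat{\sigma}_1)=0$ and $\sigma_1$ is a funnel.

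A vertex which is still in $B \setminus A$ after $N$ has been peeled has no neighbor in $N$. So (\ref{for_Right}) remains true, and when the process stops we have in addition
\begin{equation}\label{for_Left}
|N| \leq 2|D(N)| \quad \textup{for all } N \subseteq A \setminus B.
\end{equation}

\medskip\noindent
\underline{Step 3 (the remaining diagram):}
Let $\Gamma_0$ be what remains, and put $L=A \setminus B$, $R=B \setminus A$ and $\kappa=\kappa(\Gamma_0)$. Since $\kappa \leq \kappa(\Gamma_1)$, it is enough to show that $\Gamma_0$ has gain $s(\Gamma_0)-\kappa$, where $s(\Gamma_0)=|W|+\frac12(|L|+|R|)$. We find three gains for $\Gamma_0$.

Form a bipartite graph with classes $L \sqcup R$ and $W^{(1)} \sqcup W^{(2)} \sqcup R^{(1)}$, the superscripts denoting copies. Join each vertex of $L$ to all copies of its neighbors in $W \cup R$. Join each vertex of $R$ to the copies in $W^{(2)}$ of its neighbors in $W$. A matching in this graph gives a set $E_0$ as in Theorem \ref{thm_Bilinear}. So $\Gamma_0$ has gain $\mu_1$, the cardinality of a largest matching. By the deficiency form of Hall's theorem, there are $N \subseteq L$ and $Y \subseteq R$ such that
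\begin{equation*}
\mu_1=|L|+|R|-|N|-|Y|+2|D \cap W|+|D \cap R|+|Z|,
\end{equation*}
where $D=D(N)$ and $Z$ is the set of neighbors of $Y$ in $W \setminus D$.

Alternatively, peel this set $N$ from the left. By (\ref{for_Left}), Hall's theorem and Theorem \ref{thm_Bilinear}, the factor has gain $|N|$. The hidden vertices of $\Gamma_0-N$ are those in $W \setminus D$. So, by Lemma \ref{lem_Forced} and (\ref{for_Defect}), $\Gamma_0$ has gain
\begin{equation*}
\mu_2=|N|+2(|W \setminus D|-\kappa).
\end{equation*}

Finally, after peeling $N$ we may peel $Y \setminus D$ from the right. Its vertices have no neighbor in $N$. So by (\ref{for_Right}) and Hall's theorem they have two neighbors each outside $B \cup N$, all distinct, and this factor has gain $2|Y \setminus D|$ by Theorem \ref{thm_Bilinear}. The vertices of $W \setminus (D \cup Z)$ are still hidden, so $\Gamma_0$ has gain
\begin{equation*}
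\mu_3=|N|+2|Y \setminus D|+2(|W \setminus D|-|Z|-\kappa).
\end{equation*}
Now
\begin{equation*}
\frac{\mu_1}{2}+\frac{\mu_2}{4}+\frac{\mu_3}{4}
= s(\Gamma_0)-\kappa+\frac{|D \cap R|+|Y \setminus D|-|Y|}{2}
\geq s(\Gamma_0)-\kappa.
\end{equation*}
Hence one of the three gains is at least $s(\Gamma_0)-\kappa$.
\end{proof}

\section{A Choice of Weights and Proof of Theorem \ref{thm_Main}}\label{sec_ProofMain}
Fix $d$. From now on implied constants depend only on $d$, unless a subscript indicates otherwise.

Call a pair $(\Gamma,X)$ \emph{admissible} if $\Gamma$ is a graph on $V=\{1,\dots,n\}$ for some $n \geq 0$, $X \subseteq V$, $|X| \leq 2d$, and $V \setminus X$ is forced. Then $2|V \setminus X| \leq n$, so $n \leq 4d$ and there are finitely many admissible pairs. Up to relabeling, a diagram of defect zero with $|A|,|B| \leq d$ gives an admissible pair with $X=A \cup B$. This applies to the double of any funnel whose left side has at most $d$ vertices. We consider only these funnels.

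For a graph $\Gamma$ and a set $X$ of vertices, let $\overline{\Gamma}$ be obtained by deleting the edges inside $X$, coloring $X$ black, and coloring the other vertices white. Let $\eta(\Gamma,X)$ be the total number of color-preserving homomorphisms $\overline{\Gamma} \to H$, as $H$ runs over the isomorphism classes of graphs with at most $4d$ vertices, each colored black or white. Let $K=1+2\max \eta$, the maximum being over admissible pairs, and put
\begin{equation*}
\Phi(\Gamma,X):=\eta(\Gamma,X)-K|X|.
\end{equation*}
For a diagram we write $\eta(\Gamma)$ and $\Phi(\Gamma)$, taking $X=A \cup B$. The next lemma is a strict form of the reflection positivity of homomorphism numbers \cite{FLS}.

\begin{lemma}\label{lem_Convex}
Let $\Gamma=\sigma_1 \circ \tau \circ \sigma_2^t$ have defect zero and $|A|,|B| \leq d$, where $\sigma_1$ and $\sigma_2$ are funnels and $s(\tau)=0$. Let $S$ be the vertex set of $\tau$, which equals both of its sides. Form $\overline{\sigma}_1$ and $\overline{\sigma}_2$ with respect to $A$ and $B$ respectively. Then at least one of the following holds.
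\begin{itemize}
\item[(i)] $\Phi(\widehat{\sigma}_1)+\Phi(\widehat{\sigma}_2) \geq 2\Phi(\Gamma)+1$.
\item[(ii)] There is a color-preserving isomorphism $\overline{\sigma}_1 \to \overline{\sigma}_2$ fixing $S$ pointwise, and every edge of $\tau$ lies inside $A \cap B$.
\end{itemize}
\end{lemma}

\begin{proof}
Note that $A \cap B \subseteq S$. The two doubles have $2|A|-|A \cap S|$ and $2|B|-|B \cap S|$ black vertices. The sum of these numbers is at most $2|A \cup B|$. If it is smaller, then (i) holds by the choice of $K$. So we may assume that $A \cap S=B \cap S=A \cap B$, and then the colorings of $S$ in $\Gamma$, $\widehat{\sigma}_1$ and $\widehat{\sigma}_2$ agree.

For $H$ as above and a color-preserving map $\psi: S \to H$, let $n_i=n_i(H,\psi)$ be the number of homomorphisms $\overline{\sigma}_i \to H$ extending $\psi$. Let $\varepsilon=\varepsilon(H,\psi)$ be $1$ if $\psi$ sends every edge of $\tau$ not inside $A \cap B$ to an edge, and $0$ otherwise. Then
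\begin{equation*}
\eta(\widehat{\sigma}_1)+\eta(\widehat{\sigma}_2)-2\eta(\Gamma)
=\sum_{H,\psi} \bigl[ (n_1-n_2)^2+2(1-\varepsilon) \, n_1 n_2 \bigr].
\end{equation*}
If (i) fails, then every term vanishes. Take $H=\overline{\sigma}_1$ and let $\psi$ be the inclusion. Then $n_1=n_2 \geq 1$, so $\varepsilon=1$. As $\sigma_1$ has no edge inside $S$, all edges of $\tau$ lie inside $A \cap B$.

For the isomorphism we use an argument of Lov\'asz \cite{L1}. Since $n_1=n_2$ always, inclusion--exclusion over the subgraphs of $H$ shows that $\overline{\sigma}_1$ and $\overline{\sigma}_2$ have equally many extensions of $\psi$ which are surjective on vertices and edges. So each of them maps onto the other, fixing $S$. These maps must be isomorphisms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_Main}]
Let $\lambda \geq 1$ and $0<\delta \leq 1$ be constants, to be chosen in terms of $d$, and put $\rho=\delta q^{-3/4}$. For $\alpha \subseteq \F_q$ with $|\alpha| \leq 2d$ define
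\begin{equation}\label{for_y}
y(\alpha):=\sum_{(\Gamma,X)} \lambda^{\Phi(\Gamma,X)} \rho^{|V|} \sum_{\substack{x \in \F_q^V \\ x(X)=\alpha}} \chi^*_\Gamma(x),
\end{equation}
where the outer sum is over admissible pairs and $x(X)=\{x_v \mid v \in X\}$. This is an expansion of the kind used in \cite{BHK}, with a different family of graphs and different weights.

Neither admissibility nor $\Phi$ depends on the edges inside $X$. Summing over these edges produces the factor $\prod_{\{a,b\} \subseteq \alpha}(1+\chi(a-b))$. So $y(\alpha)=0$ unless $\alpha$ is a clique. An admissible pair with $|X| \leq 1$ has $V=X$. Hence $y(\emptyset)>0$ and $y(\{a\})/y(\emptyset)=\lambda^k \rho$ for all $a \in \F_q$, where $k$ depends only on $d$. Thus $y/y(\emptyset)$ has value $\lambda^k \delta q^{1/4}$, and it remains to verify the last condition in (\ref{for_SOS}).

Let $f$ be a real function on subsets of $\F_q$ with at most $d$ elements. The rows indexed by non-cliques vanish, so we may assume that $f$ is supported on cliques. Let $\mathcal{D}$ be the class of all diagrams with $|V| \leq 4d$ and $|A|,|B| \leq d$. For $\Gamma \in \mathcal{D}$ put
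\begin{equation*}
M(\Gamma):=\rho^{|V|} \sum_{x \in \F_q^V} f(x(A)) \, f(x(B)) \, \chi^*_\Gamma(x).
\end{equation*}
By (\ref{for_y}),
\begin{equation}\label{for_Form}
\sum_{\alpha,\beta} f(\alpha) f(\beta) \, y(\alpha \cup \beta)=\sum_{\Gamma} \lambda^{\Phi(\Gamma)} M(\Gamma),
\end{equation}
where $\Gamma$ runs over the diagrams in $\mathcal{D}$ of defect zero with vertex set of the form $\{1,\dots,n\}$. We must show that this is non-negative.

\medskip\noindent
\underline{Step 1 (coincidences):}
Let $\mathcal{M}=\max_{\Gamma \in \mathcal{D}} q^{-\kappa(\Gamma)/4} |M(\Gamma)|$. Let $\Gamma \in \mathcal{D}$, and let $\Delta$ contain all pairs in $A$ and all pairs in $B$. Define $M_\Delta(\Gamma)$ in the same way as $M(\Gamma)$, with $\chi_\Gamma 1_\Delta$ in place of $\chi_\Gamma^*$. We claim that
\begin{equation}\label{for_Merge}
M(\Gamma)-M_\Delta(\Gamma) \ll \delta \, q^{\kappa(\Gamma)/4} \mathcal{M}.
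\end{equation}
Split $M_\Delta(\Gamma)$ according to the partition of $V$ into the fibers of $x$. The partition into singletons gives $M(\Gamma)$. A partition which identifies an edge or a pair in $\Delta$ gives zero. Any other partition, with $|V|-j$ blocks, gives $\rho^j M(\Gamma')$, where $\Gamma' \in \mathcal{D}$ is the quotient diagram with edge multiplicities reduced modulo two.

There are at most $j$ non-singleton blocks, and they contain at most $2j$ vertices. From a largest forced set $T \subseteq W$, remove these vertices and every vertex having one of them as a child. What is left is a forced set of hidden vertices in $\Gamma'$. It omits at most $j$ merged vertices, at most $2j$ parents of merged vertices, and at most $\kappa(\Gamma)$ other hidden vertices. So $\kappa(\Gamma') \leq \kappa(\Gamma)+3j$. Since $\rho^j q^{3j/4}=\delta^j$, this proves (\ref{for_Merge}).

\medskip\noindent
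\underline{Step 2 (reduction to squares):}
For a funnel $\sigma$ with sides $A$ and $S$, let $U$ be its set of vertices outside $S$, and put
\begin{equation*}
g_\sigma(x_S):=\rho^{|U|} \sum_{x_U} f(x(A)) \, \chi^*_\sigma(x)
\qquad \textup{and} \qquad
\cE(\sigma):=(\rho q)^{|S|} \, \|g_\sigma\|^2.
\end{equation*}
Let $\cE=\max_\sigma \cE(\sigma)$. For each $\Gamma \in \mathcal{D}$, fix a factorization $\sigma_1 \circ \tau \circ \sigma_2^t$ as in Proposition \ref{prop_Factor}, and a set $\Delta_\tau$ which realizes the gain of $\tau$. Let $S_1$ and $S_2$ be the sides of $\tau$. Let $\Delta$ consist of $\Delta_\tau$, all pairs of vertices of $\sigma_1$, and all pairs of vertices of $\sigma_2$. As $\rho q=\delta q^{1/4}$, we get
\begin{align}
\notag
M_\Delta(\Gamma) &= (\rho q)^{|V(\tau)|} \, \E_x \, g_{\sigma_1}(x_{S_1}) \, g_{\sigma_2}(x_{S_2}) \, \chi_\tau(x) 1_{\Delta_\tau}(x)\\
\label{for_Middle}
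&\ll \delta^{s(\tau)} q^{\kappa(\Gamma)/4} \sqrt{\cE(\sigma_1) \, \cE(\sigma_2)}.
\end{align}
By (\ref{for_Merge}) and (\ref{for_Middle}), $\mathcal{M} \ll \cE+\delta \mathcal{M}$. So $\mathcal{M} \ll \cE$ once $\delta$ is small enough. For diagrams of defect zero, (\ref{for_Merge}) becomes
\begin{equation}\label{for_Approx}
M(\Gamma)=M_\Delta(\Gamma)+O(\delta \cE).
\end{equation}
We may also apply (\ref{for_Merge}) to the double of any funnel $\sigma$, taking for $\Delta$ the pairs inside either copy of $\sigma$. This gives
\begin{equation}\label{for_Square}
M(\widehat{\sigma})=\cE(\sigma)+O(\delta \cE).
\end{equation}

\medskip\noindent
\underline{Step 3 (the largest square dominates):}
Let $\mathcal{N}=\max_\sigma \lambda^{\Phi(\widehat{\sigma})} \cE(\sigma)$, so that $\cE \ll_\lambda \mathcal{N}$. The double of a funnel attaining this maximum occurs in (\ref{for_Form}). By (\ref{for_Square}) it contributes $\mathcal{N}+O_\lambda(\delta \mathcal{N})$. Consider any other term $\lambda^{\Phi(\Gamma)} M(\Gamma)$. By (\ref{for_Approx}) we may replace it by $\lambda^{\Phi(\Gamma)} M_\Delta(\Gamma)$, with an error $O_\lambda(\delta \mathcal{N})$.

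If $s(\tau)>0$, then $s(\tau) \geq \frac12$ and the term is $O_\lambda(\delta^{1/2} \mathcal{N})$ by (\ref{for_Middle}). If $s(\tau)=0$, we apply Lemma \ref{lem_Convex}. In case (i), (\ref{for_Middle}) gives
\begin{equation*}
\lambda^{\Phi(\Gamma)} M_\Delta(\Gamma) \ll \lambda^{-1/2} \sqrt{\lambda^{\Phi(\widehat{\sigma}_1)} \cE(\sigma_1) \; \lambda^{\Phi(\widehat{\sigma}_2)} \cE(\sigma_2)} \leq \lambda^{-1/2} \mathcal{N}.
\end{equation*}
In case (ii), recall that $f$ is supported on cliques, so that edges inside $A$ or inside $B$ contribute the factor $1$. Therefore $g_{\sigma_1}=g_{\sigma_2}$, and $\chi_\tau 1_{\Delta_\tau}=1$ wherever $g_{\sigma_1} \neq 0$. So $M_\Delta(\Gamma)=\cE(\sigma_1) \geq 0$.

The number of terms in (\ref{for_Form}) depends only on $d$. Hence
\begin{equation*}
\sum_{\alpha,\beta} f(\alpha) f(\beta) \, y(\alpha \cup \beta) \geq \bigl( 1-O(\lambda^{-1/2})-O_\lambda(\delta^{1/2}) \bigr) \, \mathcal{N}.
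\end{equation*}
Choose $\lambda$ large and then $\delta$ small, independently of $q$ and $f$. The right-hand side is then non-negative, and the theorem holds with $c_d=\lambda^k \delta$.
\end{proof}

\end{document}
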